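\documentclass[12pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,fullpage,enumerate,hyperref}
\newtheorem{conj}{Conjecture}
\newtheorem{theointro}{Theorem}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{prop}{Proposition}[subsection]
\numberwithin{equation}{subsection}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\bc}{bc}
\DeclareMathOperator{\End}{End}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\pf}{\noindent\underline{Proof}: }

\title{On Kloosterman integrals for Galois pairs and a conjecture of Jacquet and Ye}
\author{Claude}
\date{Autonomous unpublished manuscript}

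\begin{document}
\maketitle

\begin{abstract}
We prove the Jacquet--Ye fundamental lemma for every unramified reductive group, over local fields of positive characteristic and over $p$-adic fields with $p$ large. For simply connected groups we deduce the fundamental lemma for the whole spherical Hecke algebra and, in the $p$-adic case, the smooth transfer. As an application we show, under local assumptions and for groups of any Dynkin type, that Galois periods of generic cusp forms characterize the image of quadratic base change.
\end{abstract}

\tableofcontents

\addcontentsline{toc}{section}{Introduction}
\section*{Introduction}

Let $E/F$ be a quadratic extension of local or global fields and $H$ a quasi-split connected reductive group over $F$. Twisting $H$ along $E/F$ by the Chevalley involution gives a second quasi-split group $G=H^{\op}$, isomorphic to $H$ over $E$. One expects that, up to a quadratic twist, the generic representations of $H_E$ distinguished by $H$ are the base changes of representations of $G$. This principle goes back to Jacquet and Ye \cite{JY1} (see also \cite{JLR}), and its precise local form is due to Prasad \cite{Pr}. For simply connected groups the twist disappears, and the global expectation can be put as follows (see \S\ref{periods} for the terminology).

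\begin{conj}\label{conj}
Let $k'/k$ be a quadratic extension of number fields and $H$ a quasi-split, semisimple, simply connected group over $k$. A generic cuspidal representation of $H(\A_{k'})$ with a nonzero period over $H(k)\backslash H(\A_k)$ is a base change from $H^{\op}$. Conversely, if a generic cuspidal representation of $H^{\op}(\A_k)$ stays cuspidal over $k'$, it has a base change with a nonzero period.
\end{conj}

For general groups the evidence so far has been local. Beuzart-Plessis \cite{BP1} expressed the multiplicity of a square-integrable representation as an integral of its character. He deduced Prasad's predictions for the Steinberg representation and for the comparison of inner forms. With Wan \cite{BPW} he later obtained, for classical groups, a necessary condition on the parameter and the multiplicities of certain packets.

These methods do not produce a representation of $H^{\op}$. The tool proposed for that purpose in \cite{JY1} is a comparison between a relative trace formula and the Kuznetsov formula of $H^{\op}$, and it rests on an identity between Kloosterman integrals. For $H^{\op}=GL_n$ this fundamental lemma was proved by Ng\^o (\cite{Ngo1}, \cite{Ngo2}) and by Jacquet \cite{J2}. Together with the smooth transfer \cite{J1}, it underlies the theory of unitary periods \cite{FLO}. Both proofs use the Fourier transform on spaces of matrices, and to our knowledge there has been no proof for a general group. The purpose of this paper is to give one.

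\vspace{2mm}

Fix a pinning of $G$, with Borel subgroup $TN$. Let $\tau$ be the associated transposition, an anti-involution of $G$ which is trivial on $T$, and let $\xi:N\to\mathbf{G}_a$ be the sum of the simple root coordinates (see \S\ref{notations}). For $g\in G(E)$ write $g^*=\tau(\overline g)$, and set
$$X_E(F)=\{x\in G(E);\; x^*=x\}.$$
The group $G(E)$ acts by $x\cdot g=g^*xg$, and $H$ is the stabilizer of a point. Let $F$ be a non-archimedean local field with ring of integers $\cO$ and additive character $\psi$. For $t\in T(F)$, $\Phi\in C_c^\infty(X_E(F))$ and $f\in C_c^\infty(G(F))$ define
$$\Omega_E(\Phi,t)=\int_{N(E)}\Phi(n^*tn)\,\psi(\tr_{E/F}\xi(n))\,dn,$$
$$\Omega(f,t)=\int_{N(F)\times N(F)}f(\tau(n_1)tn_2)\,\psi(\xi(n_1)+\xi(n_2))\,dn_1dn_2.$$

In the next three theorems $E/F$ and $G$ are unramified, $\psi$ has conductor $\cO$, and groups of integral points have volume $1$. We write $\rho$ for the half sum of the positive absolute roots, $\eta$ for the quadratic character of $E/F$, and $p_0$ for a constant depending only on the absolute root datum of $G$.

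\begin{theointro}\label{FL}
Assume that $F$ has positive characteristic, or residual characteristic $p>p_0$. Then for all $t\in T(F)$
$$\Omega_E(\mathbf 1_{X_E(\cO)},t)=(-1)^{\langle\rho,\val t\rangle}\,\Omega(\mathbf 1_{G(\cO)},t).$$
Both integrals vanish unless $\val t\in X_*(T)$ is a sum of positive coroots.
\end{theointro}

Suppose now that $G$ is semisimple and simply connected. We say that $\Phi$ and $f$ {\it match} if $\Omega_E(\Phi,t)=\eta(\rho(t))\Omega(f,t)$ for all $t\in T(F)$. Let $\bc$ be the base change homomorphism from the spherical Hecke algebra of $G(E)$ to that of $G(F)$. These algebras act on functions on $X_E(F)$ and $G(F)$ through the right actions.

\begin{theointro}\label{Hecke}
Under the same assumption on $F$, the functions $\varphi\cdot\mathbf 1_{X_E(\cO)}$ and $\bc(\varphi)\cdot\mathbf 1_{G(\cO)}$ match for every $\varphi$ in the spherical Hecke algebra of $G(E)$.
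\end{theointro}

\begin{theointro}\label{transfer}
Assume that $F$ is $p$-adic with $p>p_0$. Every $\Phi$ matches some $f$, and every $f$ matches some $\Phi$. The singular Kloosterman integrals of matching functions also agree, up to an explicit sign (see Theorem \ref{theo transfer}).
\end{theointro}

These results allow us to compare the two trace formulas. The outcome applies in particular to $Sp_{2n}$, to spin groups and to all exceptional types.

\begin{theointro}\label{global}
Let $k'/k$, $H$ and $G=H^{\op}$ be as in Conjecture \ref{conj}. Assume that every place of $k$ which does not split in $k'$ is finite, has residual characteristic $>p_0$, and is unramified for $k'$ and for $G$. Let $v_0$ be a finite split place.
\begin{enumerate}[(i)]
\item Let $\Pi$ be an irreducible summand of the generic cuspidal spectrum of $H(\A_{k'})$ which is supercuspidal above $v_0$. If $\Pi$ has a nonzero $H$-period, it is a weak base change of a generic cuspidal representation of $G(\A_k)$.
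\item Every generic cuspidal representation of $G(\A_k)$ which is supercuspidal at $v_0$ has a weak base change which lies in the generic cuspidal spectrum of $H(\A_{k'})$ and has a nonzero $H$-period.
\end{enumerate}
\end{theointro}

Any quadratic extension satisfies this hypothesis after a suitable solvable extension of the ground field, but it is a real restriction. We do not prove the transfer for ramified or archimedean $E/F$, nor for $p$-adic fields with $p\leqslant p_0$. Thus Conjecture \ref{conj} is not obtained in full, and Prasad's local multiplicity formula is not addressed.

\vspace{2mm}

Let us outline the proof of Theorem \ref{FL}. As in \cite{Ngo1}, in equal characteristic the two integrals are exponential sums on two forms of one variety, which differ by an involution $\iota$. Our main technical result (Theorem \ref{theo sign}) is that $\iota$ acts by a sign on the cohomology computing these sums. We also borrow from Ng\^o the idea of deforming $t$ to a tuple of polynomials. When all their zeros are simple and distinct, the assertion reduces to the classical Kloosterman sum. The total space of the deformation is a space of based maps to the flag variety \cite{FM}. Its description by matrices and its involution appear in \cite{BDF} and \cite{BFN}.

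The new point is the passage from simple zeros to arbitrary ones, which uses neither purity nor a compactification. Consider the summand of the direct image on which $\iota$ has the wrong sign. Since the total space is smooth and affine, this summand lies in perverse degrees $\geqslant0$. We show that the two additive characters together depend on at least two parameters on each Mirkovi\'c--Vilonen cycle of dimension $\geqslant2$ (Lemma \ref{lem MV}). This places the same summand in perverse degrees $\leqslant-1$, so it is zero.

The first part of the paper fixes notations and recalls the classification of orbits. The second proves Theorem \ref{FL}, together with a refinement which separates the central elements. In the third we deduce Theorem \ref{transfer} by descent to Levi subgroups, in the spirit of the germ expansions of \cite{JY2}. The last part uses the trace formulas twice: over a function field to obtain Theorem \ref{Hecke}, and over a number field to obtain Theorem \ref{global}.

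\section{Preliminaries}

\subsection{Groups, measures, notations}\label{notations}

Let $G$ be a quasi-split connected reductive group over a field $F$, with an $F$-pinning $(TN,T,(x_i)_{i\in I})$. Here $I$ indexes the absolute simple roots $\alpha_i$. We normalize the opposite root subgroups $x_{-i}$ so that $x_{\pm i}$ come from the standard unipotent subgroups of $SL_2$. Let $\tau$ be the anti-involution of $G$ such that
$$\tau(t)=t\quad(t\in T),\qquad \tau(x_i(y))=x_{-i}(-y).$$
Let $\xi_i:N\to\mathbf G_a$ be the coordinate along $x_i$, and $\xi=\sum_i\xi_i$. Both $\tau$ and $\xi$ are defined over $F$. On $N\times N$ we write $\xi(n_1,n_2)=\xi(n_1)+\xi(n_2)$.

For a standard Levi subgroup $M$ we denote by $I_M$ its set of simple roots, by $Z_M$ its center, and we put $N_M=N\cap M$. Let $w_M$ be the Tits representative of the longest element of its Weyl group, built from the elements $x_i(1)x_{-i}(-1)x_i(1)$. These elements are fixed by $\tau$. If $i\mapsto i'$ is the opposition involution of $I_M$, the usual properties of Tits representatives give
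\begin{equation}\label{wM}
\tau(w_M)=w_M,\qquad w_Mx_i(y)w_M^{-1}=\tau(x_{i'}(y))\quad(i\in I_M).
\end{equation}

The variety $X_E\subset R_{E/F}G$ is defined for every separable quadratic $F$-algebra $E$. For $E=F\times F$ it is $G$, with the action $x\cdot(g_1,g_2)=\tau(g_1)xg_2$, and we then drop $E$ from the notation. In general $X_E$ is an $F$-form of this $G\times G$-variety. We write $X_{M,E}$ for its analogue for $M$.

By \eqref{wM} we have $w_G\in X_E(F)$. Its stabilizer is the twist of $G$ by $g\mapsto w_G^{-1}\tau(g)^{-1}w_G$. This is a Chevalley involution preserving $TN$, so the stabilizer is the quasi-split group $H$ with $H^{\op}=G$. We always embed $H$ in $R_{E/F}G$ in this way.

The unipotent groups below are forms of $N\times N$ or of $N_M$. Over a local field we give them the measures defined by fixed gauge forms on $N$ and $N_M$, the same for all $E$. In the unramified case the pinning defines models over $\cO$, and we choose the forms so that integral points have volume $1$.

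Finally, let $a\in F^\times$ and $s=\rho^\vee(a)\in T_{\ad}(F)$. The map
\begin{equation}\label{rescale}
x\mapsto (2\rho^\vee)(a)\,s^{-1}xs
\end{equation}
commutes with $\tau$, and carries the action of $g$ to that of $s^{-1}gs$. It therefore exchanges the Kloosterman integrals for $\psi$ and for $\psi(a\,\cdot)$, up to a positive constant and a translation of $t$. For a unit $a$ it preserves integral points. In all our identities it is thus enough to treat one character of conductor $\cO$.

\subsection{Relevant orbits}

The next lemma is a form of a classical computation of Steinberg and Gelfand--Kazhdan.

\begin{lem}\label{lem relevant}
\begin{enumerate}[(i)]
\item Let $G$ be split over a field $L$, and $g\in G(L)$. If the $N(L)\times N(L)$-orbit of $g$ meets some $w_MZ_M(L)$, then $\xi$ vanishes on the stabilizer of $g$. Otherwise there is a homomorphism $\nu:\mathbf G_a\to N\times N$ over $L$ which fixes $g$ and satisfies $\xi(\nu(y))=y$.
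\item Let $F$ have characteristic $0$. Call an $N(E)$-orbit in $X_E(F)$ relevant if $\tr_{E/F}\circ\,\xi$ vanishes on its stabilizers. The relevant orbits are represented, without repetition, by $\bigsqcup_Mw_MZ_M(F)$, where $M$ runs over the standard Levi subgroups defined over $F$.
\end{enumerate}
\end{lem}

\pf By the Bruhat decomposition each orbit contains a unique element $g$ normalizing $T$. Let $w$ be its image in the Weyl group. The stabilizer consists of the pairs $(\tau(gng^{-1})^{-1},n)$ with $n\in N\cap g^{-1}\tau(N)g$, and $\xi$ is linear on each root subgroup of it. So either $\nu$ exists or $\xi$ vanishes on the stabilizer.

In the second case, let $J$ be the set of simple roots made negative by $w$. Then $-wJ$ consists of simple roots. It follows that $ww_J$ keeps every simple root positive, where $w_J$ is the longest element for $J$. Hence $g=w_Mt$ with $I_M=J$, and by \eqref{wM} the vanishing of $\xi$ is equivalent to $t\in Z_M$. This proves (i).

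For (ii), unipotent groups have trivial $H^1$, so rational orbits correspond to Galois-stable geometric orbits. As $\tau$ is trivial on $w_MZ_M$, the Galois action on $\bigsqcup_M w_MZ_M$ does not depend on $E$. $\blacksquare$

\vspace{2mm}

Let $F$ be local and $x\in w_MZ_M(F)$, with stabilizer $N_x$ in $N(E)$. We set
$$\Omega_E(\Phi,x)=\int_{N_x\backslash N(E)}\Phi(x\cdot n)\,\psi(\tr_{E/F}\xi(n))\,dn.$$
The integrand has compact support, because orbits of unipotent groups on affine varieties are closed.

\subsection{Descent}\label{descent}

Here $F$ is $p$-adic and $G$ is semisimple and simply connected, with fundamental weights $\omega_i$. Let $\Delta_i$ be the regular function on $G_{\overline F}$ such that $\Delta_i(\tau(n_1)tn_2)=\omega_i(t)$. It is invariant under $N\times N$.

Let $M'\subset M$ be standard Levi subgroups over $F$, and write $N_M=N_{M'}U$. The map $(x,u)\mapsto x\cdot u$ identifies $X_{M',E}(F)\times U(E)$ with the open subset $X^{M'}_{M,E}$ of $X_{M,E}(F)$ where $\Delta_i\neq0$ for all $i\in I_M-I_{M'}$. For $\Phi\in C_c^\infty(X_{M,E}(F))$ set
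$$\Phi_{M'}(x)=\int_{U(E)}\Phi(x\cdot u)\,\psi(\tr_{E/F}\xi(u))\,du,\qquad x\in X_{M',E}(F).$$
The functions $\Phi$ and $\Phi_{M'}$ have the same Kloosterman integrals at the relevant points of $X_{M',E}(F)$. The product of $\Phi_{M'}$ with any element of $C_c^\infty((M'/M'_{\der})(F))$ has compact support. Finally, $\Phi\mapsto\Phi_{M'}$ maps $C_c^\infty(X^{M'}_{M,E})$ onto $C_c^\infty(X_{M',E}(F))$.

\begin{lem}\label{lem localization}
Let $\Phi\in C_c^\infty(X_{M,E}(F))$ satisfy $\Omega_E(\Phi,w_Mz)=0$ for all $z\in Z_M(F)$. Then $\Phi$ has the same Kloosterman integrals as a finite sum of functions in the spaces $C_c^\infty(X^{M'}_{M,E})$, $M'\subsetneq M$. In particular $\Omega_E(\Phi,t)=0$ when all the $|\omega_i(t)|$, $i\in I_M$, are small enough.
\end{lem}

\pf The complement of the sets $X^{M'}_{M,E}$ is the closed set $C$ where $\Delta_i=0$ for all $i\in I_M$. The relevant orbits in $C$ form a closed subset $C'\simeq Z_M(F)\times(N_{w_M}\backslash N_M(E))$. Consider the coinvariants under $N_M(E)$, twisted by our character; this is an exact functor. The coinvariants of $C_c^\infty(C-C')$ vanish by \cite{BZ} Theorem 6.9, and $\Omega_E$ identifies those of $C_c^\infty(C')$ with $C_c^\infty(Z_M(F))$. Hence $\Phi$ has the same image in the coinvariants as a function supported off $C$. We conclude with a partition of unity. $\blacksquare$

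\subsection{Change of characteristic}\label{CL}

We use the transfer principle of Cluckers and Loeser (\cite{CL}, completed by \cite{CGH}) in the following form. Consider an equality between absolutely convergent integrals of constructible exponential functions, with parameters in the valued field, the residue field and $\mathbf Z$. There is a $p_0$ such that, for local fields of residual characteristic $>p_0$, the truth of the equality for all parameters and all $\psi$ of conductor $\cO$ depends only on the residue field. Unramified groups and extensions enter this framework as in \cite{CHL}.

\section{The fundamental lemma}

\subsection{The statement}

Let $\FF=\overline{\FF}_q$, $L=\FF((z))$ and $O=\FF[[z]]$. Let $\cL$ be the $\ell$-adic Artin--Schreier sheaf attached to a nontrivial character $\psi_0$ of $\FF_q$. Let $G$ be a pinned reductive group over $\FF$. For $t\in T(L)$ set
$$Y_t=\{(n_1,n_2)\in (N(L)/N(O))^2;\;\tau(n_1)tn_2\in G(O)\}.$$
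This is a variety of finite type (see \S\ref{family}). It carries the involution $\iota(n_1,n_2)=(n_2,n_1)$ and the $\iota$-invariant function $h=\Res\,\xi(n_1,n_2)\,dz$.

\begin{theo}\label{theo sign}
The involution $\iota$ acts on $H_c^*(Y_t,h^*\cL)$ by $(-1)^{\langle\rho,\val t\rangle}$.
\end{theo}

Write $t=uz^\lambda$ with $u\in T(O)$. If $Y_t$ is not empty, $\lambda$ lies in the coroot lattice. Replacing $n_1$ by $un_1u^{-1}$ identifies $Y_t$ with the variety $Y_\lambda:=Y_{z^\lambda}$ formed in the simply connected cover of $G_{\der}$. The function and the involution become
\begin{equation}\label{hu}
h_u=\Res\,\xi(u^{-1}n_1u,n_2)\,dz,\qquad \iota_u(n_1,n_2)=(un_2u^{-1},u^{-1}n_1u).
\end{equation}
Until the end of \S\ref{end} we may therefore take $G$ semisimple and simply connected, provided we let $u$ run over $T_{\ad}(O)$. We write $\lambda=\sum d_i\alpha_i^\vee$ and $d=\langle\rho,\lambda\rangle=\sum d_i$.

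\subsection{A dimension estimate}

Define $r=(r_1,r_2):Y_\lambda\to(L/O)^I\times(L/O)^I$ by $r_j=(\xi_i(n_j))_{i\in I}$. The group $T_{\ad}(O)=(O^\times)^I$ acts on $Y_\lambda$ by $(n_1,n_2)\mapsto(c^{-1}n_1c,cn_2c^{-1})$. This action turns $r$ into $(c^{-1}r_1,cr_2)$.

In the affine Grassmannian let $S_+^\nu$ and $S_-^\nu$ be the orbits of $z^\nu$ under $N(L)$ and $\tau(N)(L)$. The map
$$(n_1,n_2)\mapsto n_2G(O)=z^{-\lambda}\tau(n_1)^{-1}G(O)$$
identifies $Y_\lambda$ with $S_+^0\cap S_-^{-\lambda}$. The second expression shows that $r_1$ extends to all of $S_-^{-\lambda}$. Translation by $z^\beta$ identifies $S_+^{-\beta}\cap S_-^{-\lambda}$ with $Y_{\lambda-\beta}$, and this identification preserves $r_1$. The closure of $S_+^0$ is the union of the $S_+^{-\beta}$ with $\beta$ a sum of positive coroots (\cite{MV} Proposition 3.1).

\begin{lem}\label{lem MV}
The variety $Y_\lambda$ is empty unless all $d_i\geqslant0$, and $\dim Y_\lambda\leqslant d$. Let $C$ be an irreducible component of dimension $d$.
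\begin{enumerate}[(i)]
\item If $d\geqslant1$, neither $r_1$ nor $r_2$ vanishes identically on $C$.
\item If $d\geqslant2$, then $\dim r(C)\geqslant2$.
\end{enumerate}
\end{lem}

\pf Use the split structure of $G$ over $\FF_q$. The formulas of Gindikin--Karpelevich and Casselman--Shalika (\cite{CS} I Theorem 3.1 and II Theorem 5.4) read
$$\sum_\lambda q^{-d}\,|Y_\lambda(\FF_q)|\,e^\lambda=\prod_{\alpha>0}\frac{1-q^{-1}e^{\alpha^\vee}}{1-e^{\alpha^\vee}},$$
$$\sum_\lambda q^{-d}\sum_{Y_\lambda(\FF_q)}\psi_0(\Res\,\xi(n_2)\,dz)\,e^\lambda=\prod_{\alpha>0}(1-q^{-1}e^{\alpha^\vee}).$$
They hold over all finite extensions of $\FF_q$. The first gives the first sentence of the lemma. The second shows that for $d\geqslant1$ the inner exponential sum is $O(q^{d-1})$.

If $r_2$ vanished on $C$, the cohomology computing this sum would be nonzero in degree $2d$. There Frobenius has eigenvalues of modulus $q^d$, and by Deligne's bound those in lower degrees are smaller. This contradicts the estimate. Exchanging $n_1$ and $n_2$ gives the same for $r_1$, whence (i).

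Suppose that $d\geqslant2$ and $\dim r(C)\leqslant1$. The connected group $T_{\ad}(O)$ preserves $C$. The orbit of a point $(r_1,r_2)$ has dimension $\sum_im_i$, where $m_i$ is the larger of the pole orders of $r_{1,i}$ and $r_{2,i}$. By (i), there are thus an index $i$ and a constant $\gamma\neq0$ such that $r(C)$ is the hyperbola
$$r_{1,i}=az^{-1},\qquad r_{2,i}=bz^{-1},\qquad ab=\gamma,$$
all other coordinates being zero.

Let $\overline C$ be the closure of $C$ in $S_-^{-\lambda}$. On $\overline C$ the map $r_1$ is still given by a single regular function $a$, and $a$ has no zero on $C=\overline C\cap S_+^0$. A cocharacter of $T$ contracts $S_-^{-\lambda}$ to $z^{-\lambda}$. So $\overline C$ contains this point, where $a$ vanishes. Hence the zero locus of $a$ has an irreducible component of dimension $d-1$. This component lies in the finite union of the $S_+^{-\beta}\cap S_-^{-\lambda}\simeq Y_{\lambda-\beta}$ with $\beta\neq0$. By the dimension bound, its generic point is that of a $(d-1)$-dimensional component of $Y_{\lambda-\beta}$ for a simple coroot $\beta$. On that component $r_1$ vanishes identically. As $d-1\geqslant1$, this contradicts (i). $\blacksquare$

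\vspace{2mm}

Choose $e$ so large that \eqref{hu} depends only on the class of $u$ in $J=T_{\ad}(O/z^e)$, and that $r$ has poles of order at most $e$.

\begin{prop}\label{prop local}
\begin{enumerate}[(i)]
\item If $d=1$, then $H_c^j(Y_\lambda,h_u^*\cL)=0$ for $j\neq1$, and $\iota_u$ acts by $-1$.
\item If $d\geqslant2$, the set of $u\in J$ with $H_c^j(Y_\lambda,h_u^*\cL)\neq0$ has codimension at least $j-2d+2$.
\end{enumerate}
\end{prop}

\pf (i) Let $\lambda=\alpha_i^\vee$. A computation in $SL_2$ shows that $(x_i(az^{-1}),x_i(bz^{-1}))$ lies in $Y_\lambda$ exactly when $ab=1$. By the point count above, these pairs form all of $Y_\lambda$. In the coordinate $b\in\mathbf G_m$ we have $h_u=b+\gamma/b$ and $\iota_u(b)=\gamma/b$ for some $\gamma\neq0$. This is the classical Kloosterman sum, whose cohomology lies in degree $1$. Moreover $h_u:\mathbf G_m\to\mathbf A^1$ is the quotient by $\iota_u$. So the invariant part is $H_c^*(\mathbf A^1,\cL)=0$.

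(ii) View $r$ as a map to the vector space $V=((z^{-e}O/O)^I)^2$. Let $W\subset V$ be an irreducible subvariety over which the generic fiber of $r$ has dimension $\delta\geqslant0$. We claim that
$$2\delta+\dim W\leqslant 2d-2.$$
This is clear if $\delta+\dim W\leqslant d-1$. Otherwise a $d$-dimensional component of $Y_\lambda$ dominates $W$. Then $\dim W\geqslant2$ by Lemma \ref{lem MV}, and $2\delta+\dim W=2d-\dim W$.

The claim shows that $Rr_!\overline{\mathbf Q}_\ell[2d-2]\in{}^pD^{\leqslant0}$. The Fourier--Deligne transform is $t$-exact (\cite{Lau} Th\'eor\`eme 1.3.2.3). Hence the set of $c=(c_1,c_2)$ in $V^*=((O/z^e)^I)^2$ with $H_c^j(Y_\lambda,\langle c,r\rangle^*\cL)\neq0$ has codimension at least $j-2d+2$. For $c$ in the open subset $J\times J$, the action of $T_{\ad}(O)$ carries $\langle c,r\rangle$ to $h_u$ with $u=(c_1c_2)^{-1}$. The map $c\mapsto u$ is smooth and surjective, so (ii) follows. $\blacksquare$

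\subsection{A family over a space of polynomials}\label{family}

Let $\mathbf A^\lambda\simeq\mathbf A^d$ be the space of tuples $(Q_i)_{i\in I}$ of monic polynomials with $\deg Q_i=d_i$. Write $Q=\prod Q_i$ and $t_Q=\prod\alpha_i^\vee(Q_i)$. For an $\FF$-algebra $R$, let $\mathcal Z(R)$ be the set of triples $((Q_i),n_1,n_2)$ with $(Q_i)\in\mathbf A^\lambda(R)$ and
$$n_1,n_2\in N(R[z,Q^{-1}])/N(R[z]),\qquad \tau(n_1)t_Qn_2\in G(R[z]).$$

\begin{lem}\label{lem zastava}
$\mathcal Z$ is a smooth affine variety of pure dimension $2d$.
\end{lem}

\pf The ring $R[z,Q^{-1}]$ is the direct sum of $R[z]$ and of the functions vanishing at $\infty$. Since $N$ is unipotent, each $n_j$ has a unique representative which is regular at $\infty$ with value $1$. So $\mathcal Z$ is closed in an ind-affine ind-scheme.

Put $B^-=\tau(TN)$ and $g=\tau(n_1)t_Qn_2$. The maps $B^-g$ on $\mathbf A^1$ and $B^-n_2$ near $\infty$ glue to a map $\phi:\mathbf P^1_R\to B^-\backslash G$ of degree $\lambda$ with $\phi(\infty)=B^-$.

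Conversely, let $\phi$ be such a map. The pullback of the Schubert divisor $\Delta_i=0$ determines $Q_i$. The conditions $\Delta_i=Q_i$ single out a lift of $\phi_{\mid\mathbf A^1}$ to $\tau(N)\backslash G$. As $\mathbf A^1_R$ is affine, this lifts to an element $g\in G(R[z])$, unique up to $\tau(N)(R[z])$. Its decomposition over $R[z,Q^{-1}]$ gives $n_1$ and $n_2$.

Thus $\mathcal Z$ is the scheme of based maps of degree $\lambda$. It is of finite type, hence affine. The tangent bundle $\mathcal T$ of the flag variety is globally generated, so $H^1(\mathbf P^1,\phi^*\mathcal T(-\infty))=0$. Therefore $\mathcal Z$ is smooth of dimension $\deg\phi^*\mathcal T=2d$. $\blacksquare$

\vspace{2mm}

In the definition of $\mathcal Z$ we may replace $R[z]$ by its $Q$-adic completion. The points of $T_{\ad}$ over this completion then act on the $n_j$ by conjugation. As the poles of the $n_j$ are bounded, the action factors through $T_{\ad}(R[z]/Q^m)$ for $m$ large. Let $\cJ\to\mathbf A^\lambda$ be the smooth affine group scheme with these points, and let $D=\dim\cJ$.

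Set $\mathcal Y=\mathcal Z\times_{\mathbf A^\lambda}\cJ$, with projection $\pi:\mathcal Y\to\cJ$. The variety $\mathcal Y$ is smooth and affine, of pure dimension $D+d$. The formulas \eqref{hu}, with the sum of the residues at the zeros of $Q$, define a function $h$ on $\mathcal Y$ and an involution $\iota$ over $\cJ$ preserving $h$.

Fix $(Q_i)\in\mathbf A^\lambda(\FF)$. For a zero $x$ of $Q$, let $\lambda_x$ be the valuation of $t_Q$ at $x$ and $d_x=\langle\rho,\lambda_x\rangle$. For $u$ in the fiber of $\cJ$, write $ut_Q=u_x(z-x)^{\lambda_x}$ near $x$. By the Chinese remainder theorem, $u\mapsto(u_x)_x$ identifies this fiber with $\prod_xT_{\ad}(O/z^{md_x})$, and
\begin{equation}\label{factorization}
(\pi^{-1}(u),h,\iota)\simeq\Big(\prod_xY_{\lambda_x},\ \sum_xh_{u_x},\ \prod_x\iota_{u_x}\Big).
\end{equation}

\subsection{End of the proof}\label{end}

Let $K$ be the direct summand of $R\pi_!h^*\cL$ on which $\iota$ acts by $-(-1)^d$. We show that $K=0$. Its stalks over the point $Q_i=z^{d_i}$ then give Theorem \ref{theo sign}.

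Since $\mathcal Y$ is smooth and $\pi$ is affine, Artin's theorem (\cite{BBD} Corollaire 4.1.2) gives
\begin{equation}\label{lower}
K[D+d]\in{}^pD^{\geqslant0}.
\end{equation}

Let $\mathbf A^\lambda_s$ be the locus where $Q$ has exactly $s$ distinct zeros. It has codimension $d-s$. Over $\mathbf A^\lambda_d$ all the $d_x$ equal $1$, so $K$ vanishes there by \eqref{factorization}, the K\"unneth formula and Proposition \ref{prop local}(i).

Let $s<d$, so that some $d_x$ is at least $2$. By the K\"unneth formula and Proposition \ref{prop local}, the locus where $\mathcal H^j(K)\neq0$ meets each fiber of $\cJ$ over $\mathbf A^\lambda_s$ in codimension at least
$$j-\sum_x(2d_x-1)+1=j-2d+s+1.$$
Its part over $\mathbf A^\lambda_s$ therefore has codimension at least $j-d+1$ in $\cJ$. As this holds for all $s$, we get $K[D+d]\in{}^pD^{\leqslant-1}$. Together with \eqref{lower}, this forces $K=0$. $\blacksquare$

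\subsection{Separation of the central elements}

The unit function does not distinguish between the points $w_Mz$ with $z\in Z_M(\cO)$, and the transfer requires functions which do. Let $M$ be a standard Levi subgroup of a semisimple simply connected group over $\FF$, and form $Y_t$ in $M$. For $\zeta\in Z_M(\FF)$, let $Y_{t,\zeta}\subset Y_t$ be the closed subvariety where $\tau(n_1)tn_2$ reduces modulo $z$ into $w_M\zeta N_M$. It is stable under $\iota$ by \eqref{wM}. It is empty for all but finitely many $\zeta$, because $t$ determines the image of $\zeta$ in $M/M_{\der}$.

\begin{prop}\label{prop separation}
There is an integer $a$, depending only on the root datum and not on $\FF$, such that if $\val\omega_i(t)\geqslant a$ for all $i\in I_M$, then restriction gives an isomorphism
$$H_c^*(Y_t,h^*\cL)\simeq\bigoplus_\zeta H_c^*(Y_{t,\zeta},h^*\cL).$$
In particular $\iota$ acts on each summand by $(-1)^{\langle\rho,\val t\rangle}$.
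\end{prop}

\pf Fix a representation of $M$ over $\mathbf Z$ which gives a closed embedding $M\subset\End(V)$. Put $s=(2\rho^\vee)(z)$, and for $b\geqslant1$ set
$$N_b=s^{-b}N_M(O)s^b,\qquad \Lambda_b=z^{e_b}s^b\End(V)(O)s^b.$$
We choose the integers $e_b$ so that $z\End(V)(O)\supset\Lambda_1\supset\Lambda_2\supset\cdots$. The groups $N_b$ exhaust $N_M(L)$, and $N_b\times N_b$ preserves $\Lambda_b$. Let $\mathcal N_b$ be the quotient of $N_b\times N_b$ by a normal congruence subgroup $\Gamma_b\subset N_M(O)^2$ which fixes all the classes $g+\Lambda_b$ with $g\in M(O)$. It is a group scheme of finite type over $\mathbf Z$.

Call $g\in M(O)$ {\it $b$-movable} if $g+\Lambda_b$ is fixed by a homomorphism $\nu:\mathbf G_a\to\mathcal N_b$ which satisfies $\Res\,\xi(\nu(y))\,dz=y$ and is conjugate to one with matrix entries of degree $\leqslant b$ in $y$. This property depends only on $g+\Lambda_b$ and is invariant under $N_M(O)^2$. By Chevalley's theorem it defines a constructible subset of the arc scheme of $M$ over $\mathbf Z$.

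Let $\mathcal C_a$ be the constructible set of arcs $g$ such that
\begin{itemize}
\item $\val\Delta_i(g)\geqslant a$ for all $i\in I_M$;
\item $g$ does not reduce into $w_MZ_MN_M$;
\item $g$ is not $b$-movable for any $b\leqslant a$.
\end{itemize}
Suppose that a geometric point $g$ lies in all the $\mathcal C_a$. Then $\Delta_i(g)=0$ for $i\in I_M$, and $g$ is not a point of the closed subscheme $w_MZ_MN_M$. So we are in the second case of Lemma \ref{lem relevant}(i), over a field of Laurent series. If $\nu$ is the homomorphism given there, $y\mapsto\nu(yz^{-1})$ shows that $g$ is $b$-movable for large $b$, a contradiction. An affine scheme is compact in the constructible topology, so some $\mathcal C_a$ is empty. We take this $a$.

For $t$ as in the statement, we must show that $h^*\cL$ has no compactly supported cohomology on the complement of the $Y_{t,\zeta}$. Partition this complement according to the least $b$ for which $g=\tau(n_1)tn_2$ is $b$-movable. Refine the partition into locally closed pieces, each defined by an $N_M(O)^2$-invariant condition on $g+\Lambda_b$ for the corresponding $b$.

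Replace a piece by its inverse image in $N_M(L)^2/\Gamma_b$. This is a torsor under a connected unipotent group, so the cohomology changes only by a shift and a twist. The map $(n_1,n_2)\mapsto g+\Lambda_b$ is now well defined. On each of its fibers $\mathbf G_a$ acts by right multiplication through some $\nu$, and $y\in\mathbf G_a$ changes $h$ into $h+y$. The fiber is thus a product with an affine line on which $h$ is the coordinate, and its cohomology vanishes. $\blacksquare$

\subsection{Proof of Theorem \ref{FL}}

First let $F=\FF_q((z))$. The pinned group $G$ comes from $\FF_q$, and by \eqref{rescale} we may take $\psi(y)=\psi_0(\Res\,y\,dz)$. For $t\in T(F)$, the variety $Y_t$ has a Frobenius $\mathrm{Fr}$ commuting with $\iota$. Then $\iota\,\mathrm{Fr}$ is the Frobenius of a second $\FF_q$-structure, and $h$ is rational for both.

By Lang's theorem the fixed points of $\mathrm{Fr}$ are the pairs in $Y_t$ with $n_j\in N(F)/N(\cO)$. Those of $\iota\,\mathrm{Fr}$ are the pairs $(\overline n,n)\in Y_t$ with $n\in N(E)/N(\cO_E)$. Hence $\Omega(\mathbf 1_{G(\cO)},t)$ and $\Omega_E(\mathbf 1_{X_E(\cO)},t)$ are the alternating traces of $\mathrm{Fr}$ and $\iota\,\mathrm{Fr}$ on $H^*_c(Y_t,h^*\cL)$. Theorem \ref{theo sign} gives the identity. The case of characteristic $0$ follows by \S\ref{CL}. $\blacksquare$

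\vspace{2mm}

We can run the same argument on $Y_{t,\zeta}$. Since $a$ does not depend on the field, \S\ref{CL} applies again, and we obtain the following.

\begin{prop}\label{prop refined}
Let $F$ be as in Theorem \ref{FL}, $M$ a standard Levi subgroup of an unramified semisimple simply connected group, and $\zeta\in Z_M(\FF_q)$. Let $\Phi_\zeta$, resp. $f_\zeta$, be the characteristic function of the set of $x$ in $X_{M,E}(\cO)$, resp. in $M(\cO)$, which reduce into $w_M\zeta N_M$ and satisfy $\val\Delta_i(x)\geqslant a$ for all $i\in I_M$. Then
$$\Omega_E(\Phi_\zeta,t)=\eta(\rho(t))\,\Omega(f_\zeta,t),\qquad t\in T(F).$$
\end{prop}

\section{The smooth transfer}

\subsection{The statement}

In this part $F$ is $p$-adic with $p>p_0$, the extension $E/F$ is unramified, $\psi$ has conductor $\cO$, and $G$ is unramified, semisimple and simply connected. We enlarge $p_0$ so that $p$ does not divide the order of the center of any $M_{\der}$. Matching is defined for a standard Levi subgroup $M$ with the same factor $\eta(\rho(t))$ as for $G$. The case $M=G$ of the next result is Theorem \ref{transfer}.

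\begin{theo}\label{theo transfer}
\begin{enumerate}[(i)]
\item Every $\Phi\in C_c^\infty(X_{M,E}(F))$ matches some $f\in C_c^\infty(M(F))$, and conversely.
\item If $\Phi$ and $f$ match, then for all standard $M'\subset M$ and all $z\in Z_{M'}(F)$
$$\Omega_E(\Phi,w_{M'}z)=\eta(\rho(z))\,\Omega(f,w_{M'}z).$$
\end{enumerate}
\end{theo}

\subsection{A density lemma}

The following argument is adapted from the proof by Lapid and Mao that Bessel functions are nonzero (\cite{LM2}, appendix), which itself follows an idea of Ichino and Zhang. In this section we write $N$ for $N_M(F)$, $\psi_N$ for $\psi\circ\xi$, and $N^{\der}$ for the common kernel of the $\xi_i$. We need two known facts.
\begin{enumerate}[(a)]
\item The Harish-Chandra function $\Xi^M$ is integrable on $N^{\der}$ (\cite{SV} \S6.3, \cite{BP2} Appendix B.3).
\item For a compact open subgroup $K_0\subset M(F)$ there is a compact open subgroup $N_0\subset N$ with the following property. If $c$ is a matrix coefficient of two $K_0$-fixed vectors in an irreducible representation, then $\int_{N_1}c\,\psi_N$ is the same for all compact open subgroups $N_1\supset N_0$ (\cite{LM1} Proposition 2.3). By direct integral decomposition this extends to all unitary representations.
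\end{enumerate}

\begin{lem}\label{lem density}
Let $f\in C_c^\infty(M(F))$. Assume that $\Omega(f,t)=0$ whenever all the $|\omega_i(t)|$, $i\in I_M$, are small enough. Then $\Omega(f,w_Mz)=0$ for all $z\in Z_M(F)$.
\end{lem}

\pf Multiply $f$ by the characteristic function of $\{|\Delta_i|\leqslant\epsilon,\ i\in I_M\}$. This does not change the integrals at $w_Mz$, so we may assume that $\Omega(f,t)=0$ for all $t$. Set
$$W(g)=\int_Nf(\tau(n)g)\psi_N(n)\,dn,\qquad c(g)=\int_{\tau(N)\backslash M(F)}W(yg)\overline{W(y)}\,dy.$$
Then $\Omega(f,t)=\int_NW(tn)\psi_N(n)\,dn$. By \eqref{wM} we also have $W(w_Mzn)\psi_N(n)=\Omega(f,w_Mz)$ for $n\in N$.

The function $W$ is right invariant under a compact open subgroup $K_0$. So the integrals $\int_NW(tn)\psi'(n)\,dn$ vanish for all $t$ and all $\psi'$ in the orbit of $\psi_N$ under $K_0\cap T(F)$. This orbit is open in the dual of $N/N^{\der}$. Take $N_0$ as in (b), so large that the orbit contains every character agreeing with $\psi_N$ on $N'=N_0N^{\der}$. Fourier inversion on $N/N^{\der}$ gives
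$$\int_{N'}W(yn)\psi_N(n)\,dn=0$$
for all $y$ in the open cell, hence for almost all $y$.

The representation $L^2(\tau(N)\backslash M(F))$ is tempered, so the matrix coefficient of $|W|$ is bounded by a multiple of $\Xi^M$ \cite{CHH}. By (a) we may apply Fubini's theorem, and we get $\int_{N'}c\,\psi_N=0$. As $N'$ is a union of compact open subgroups containing $N_0$, (b) gives $\int_{N_0}c\,\psi_N=0$. This last integral is $\vol(N_0)\lVert W'\rVert^2$, where $W'(y)$ is the average of $W(yn)\psi_N(n)$ over $N_0$. Thus $W'=0$, and $\Omega(f,w_Mz)=W'(w_Mz)=0$. $\blacksquare$

\subsection{Proof of Theorem \ref{theo transfer}}

Call a matching pair $(\Phi,f)$ {\it good} if it satisfies (ii) for $M'=M$. The pairs $(\Phi_\zeta,f_\zeta)$ of Proposition \ref{prop refined} are good. Indeed, both integrals at $w_Mz$ equal $1$ if $z\in Z_M(\cO)$ reduces to $\zeta$, and $0$ otherwise.

A good pair stays good when both functions are multiplied by a locally constant function on $(M/M_{\der})(F)$. It also stays good when both are translated by $z\in Z_M(F)$ and $f$ is multiplied by $\eta(\rho(z))$. By our assumption on $p$, the map
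$$Z_M(\cO)\to(M/M_{\der})(F)\times Z_M(\FF_q)$$
is injective. Taking linear combinations, we see that every element of $C_c^\infty(Z_M(F))$ has the form $z\mapsto\Omega_E(\Phi,w_Mz)$ for a good pair $(\Phi,f)$.

We prove (i) by induction on $|I_M|$, the case $M=T$ being trivial. Given $\Phi$, we may subtract the first member of a good pair and assume that $\Omega_E(\Phi,w_Mz)=0$ for all $z$. By Lemma \ref{lem localization} we may then assume that $\Phi\in C_c^\infty(X^{M'}_{M,E})$ with $M'\subsetneq M$. By induction $\Phi_{M'}$ matches a function on $M'(F)$, and by \S\ref{descent} this function has the form $f_{M'}$. Then $\Phi$ matches $f$. The converse is proved in the same way.

For (ii), replace $\Phi$ and $f$ by $\Phi_{M'}$ and $f_{M'}$, cut off to a compact open neighborhood of the image of $w_{M'}z$ in $(M'/M'_{\der})(F)$. This reduces us to $M'=M$. After subtracting a good pair we may assume that $\Omega_E(\Phi,w_Mz)=0$ for all $z$. By Lemma \ref{lem localization}, $\Omega_E(\Phi,t)$ vanishes when the $|\omega_i(t)|$ are small, and hence so does $\Omega(f,t)$. Lemma \ref{lem density} gives $\Omega(f,w_Mz)=0$. $\blacksquare$

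\section{Applications to quadratic base change}

\subsection{The two trace formulas}\label{RTF}

Let $k'/k$ be a separable quadratic extension of global fields, with rings of adeles $\A$ and $\A'$. Let $G$ be quasi-split, semisimple and simply connected over $k$, and $\psi$ a nontrivial character of $\A/k$. For factorizable $\Phi\in C_c^\infty(X_{k'}(\A))$ set
$$\theta_\Phi(g)=\sum_{x\in X_{k'}(k)}\Phi(x\cdot g),\qquad I(\Phi)=\int_{N(k')\backslash N(\A')}\theta_\Phi(n)\,\psi(\tr\xi(n))\,dn.$$
The same definitions for $k\times k$ give a distribution $J(f)$ on $G(\A)$. By \eqref{wM}, it is the Kuznetsov distribution of the function $f^\flat(g)=f(w_Gg)$.

We use global gauge forms, so that all unipotent adelic quotients have volume $1$. At an inert place this rescales the two local integrals by the same constant. Over a number field, Lemma \ref{lem relevant} gives the finite expansion
\begin{equation}\label{geom}
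I(\Phi)=\sum_M\sum_{z\in Z_M(k)}\prod_v\Omega_{k'_v}(\Phi_v,w_Mz),
\end{equation}
and similarly for $J(f)$. In any characteristic, if some $\Phi_v$ is supported in the open cell, the same formula holds with only the term $M=T$.

At a split place the two local spaces coincide and every function matches itself. If the place is also unramified, $\tau$ preserves the double cosets of $G(\cO_v)$. Hence $\varphi\cdot\mathbf 1=\bc(\varphi)\cdot\mathbf 1$, where $\bc(\varphi_1\otimes\varphi_2)=\varphi_1*\varphi_2$.

Assume that $\Phi_{v_0}=f_{v_0}$ is a cusp form at a finite split place $v_0$. Then $\theta_\Phi$ is cuspidal and of uniform moderate growth. It is therefore rapidly decreasing with all its derivatives (\cite{MW} \S I.2), and is a smooth vector of the cuspidal spectrum. Let $S\ni v_0$ be a finite set of places outside which all data are unramified and $\Phi_v$, $f_v$ are the unit functions.

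Decompose $\theta_\Phi=\sum_c\theta_{\Phi,c}$ according to the characters $c$ of the spherical Hecke algebra of $G(\A')$ away from $S$. Let $I_c(\Phi)$ be the Whittaker coefficient of $\theta_{\Phi,c}$. The decomposition converges unconditionally among smooth vectors, so $\sum_c|I_c(\Phi)|<\infty$. Define $J_{c'}(f)$ likewise, for the Hecke algebra of $G(\A)$ acting on the second variable. Then
\begin{equation}\label{spec}
I(\varphi\cdot\Phi)=\sum_cc(\varphi)I_c(\Phi),\qquad J(\bc(\varphi)\cdot f)=\sum_{c'}c'(\bc\varphi)J_{c'}(f).
\end{equation}

Let $\Sigma$ be a set of places outside $S$, and suppose that the two left hand sides agree for all $\varphi$ in the Hecke algebra at $\Sigma$. The $c$ and $c'\circ\bc$ form a bounded family of $*$-characters. The Stone--Weierstrass theorem then gives, for each character $c_0$ of that algebra,
\begin{equation}\label{separate}
\sum_{c_{\mid\Sigma}=c_0}I_c(\Phi)=\sum_{(c'\circ\bc)_{\mid\Sigma}=c_0}J_{c'}(f).
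\end{equation}

\subsection{First application: the spherical Hecke algebra}

We prove Theorem \ref{Hecke}. The idea of passing from the unit to the whole Hecke algebra by a global argument is due to Clozel \cite{Clo}. Here the spectral input is the following theorem of V.~Lafforgue (\cite{Laf}, and \S12 there for non-split groups). Over a function field, the Satake parameters of a cuspidal representation unramified outside $S$ are the semisimplified Frobenius classes of a continuous $\ell$-adic Langlands parameter unramified outside $S$.

\begin{lem}\label{lem cusp}
Let $G$ be split over a local field $F_0$ with large enough residue field. For any nontrivial $\psi$ there is a cusp form $f\in C_c^\infty(G(F_0))$ such that $\Omega(f,\cdot)$ is nonzero on $T(F_0)$.
\end{lem}

\pf By \eqref{rescale} we may assume that $\psi$ induces a nontrivial character of the residue field $\FF_Q$. Consider the functions on $G(\FF_Q)$ which transform under $N(\FF_Q)^2$ by $(\psi\circ\xi)^{-1}$. By Lemma \ref{lem relevant}(i), those vanishing on the open cell form a space of dimension $O(Q^{|I|-1})$. The characters in general position of a Coxeter torus give at least a constant times $Q^{|I|}$ generic cuspidal representations \cite{DL}. Their Bessel functions, translated by $w_G$, are linearly independent. So one of them is nonzero at a point of $T(\FF_Q)$.

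Let $f$ be its inflation to $G(\cO)$, extended by zero. This is a cusp form, and $\Omega(f,t)=f(t)$ for $t\in T(\cO)$. $\blacksquare$

\vspace{2mm}

Let $F=\FF_q((z))$. Take $k=\FF_q(z)$ and $k'=\FF_{q^2}(z)$, regard $G$ as a constant group, and let $v$ be the place $z=0$. Define $\psi$ by the form $dz/P$ with $P$ irreducible of degree $2$. It has conductor $\cO_w$ at each inert place $w$.

Fix $\varphi$ in the Hecke algebra at $v$. Choose a split place $v_0$ to which Lemma \ref{lem cusp} applies, and let $\Phi_{v_0}=f_{v_0}$ be the resulting cusp form. Kloosterman integrals are locally constant in $t$, and the induced torus $T$ satisfies weak approximation. So it suffices to prove the identity at a point $t\in T(k)$ with $\Omega(f_{v_0},t)\neq0$.

Take the unit functions at $v$ and at almost all places. At the remaining places $w\neq v_0$, of which we keep at least one, take matching functions supported in the open cell. We can arrange that all the integrals at $t$ away from $v$ are nonzero. After shrinking one support, $t$ is the only element of $T(k)$ contributing to $I(\varphi\cdot\Phi)$ or to $J(\bc(\varphi)\cdot f)$. By Theorem \ref{FL} and the product formula for $\eta$, we are reduced to proving
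\begin{equation}\label{goal}
I(\varphi\cdot\Phi)=J(\bc(\varphi)\cdot f).
\end{equation}

Take $S$ not containing $v$, and let $\Sigma$ be the set of split places outside $S$. By Theorem \ref{FL} and \eqref{geom}, the identity \eqref{separate} holds for $\Sigma$.

By Lafforgue's theorem, each character $c$ or $c'\circ\bc$ which occurs comes from a parameter of the Galois group of $k'$. The places of $k'$ above $\Sigma$ have density one, so their Frobenius elements are dense by Chebotarev's theorem. If two such characters agree at $\Sigma$, every invariant function on the $L$-group therefore takes the same values on the two parameters. In particular the two characters agree at $v$. So their value on $\varphi$ depends only on $c_0$. Multiply \eqref{separate} by this value and sum over $c_0$. By \eqref{spec} we get \eqref{goal}.

\vspace{2mm}

It remains to pass to characteristic $0$ with a bound on $p$ independent of $\varphi$. Let $\varpi$ be a uniformizer and $\delta$ the modulus character of the Borel subgroup of $G(E)$. For a dominant $E$-rational cocharacter $\mu$ of $T$, let $W_\mu$ be the function supported on $N(E)\varpi^\mu G(\cO_E)$ with
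$$W_\mu(n\varpi^\mu g)=\psi(\tr\xi(n))\,\delta(\varpi^\mu)^{1/2},\qquad g\in G(\cO_E).$$
Then
$$\Omega_E(\varphi\cdot\mathbf 1_{X_E(\cO)},t)=\int_{G(E)}\mathbf 1_{X_E(\cO)}(t\cdot g)\,(W_0*\varphi)(g)\,dg,$$
and there is a similar formula on $G(F)$. By the Casselman--Shalika formula, $W_0*\varphi=W_\mu$ when the Satake transform of $\varphi$ is the Weyl character of index $\mu$.

The Hecke algebra is spanned by the functions $\varphi_\mu$ with Satake transform $\sum_we^{w\mu}$, the sum being over the relative Weyl group. The transforms of $\varphi_\mu$ and $\bc(\varphi_\mu)$ are sums of a bounded number of monomials. By Weyl's formula, each is a sum of a bounded number of Weyl characters, whose signs and indices are piecewise affine functions of $\mu$. The identities for all the $\varphi_\mu$ thus form a single identity between constructible exponential integrals, with parameters $t$ and $\mu$, and \S\ref{CL} applies. $\blacksquare$

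\subsection{Second application: Galois periods}\label{periods}

Let $k'/k$ and $G$ be as in Theorem \ref{global}. The character $\eta$ of $k'/k$ is then a character of the class group. The class of the different is a square by Hecke's theorem, so it is represented by a split prime. We may therefore fix $\psi$ with conductor $\cO_v$ at every inert place. Any other choice amounts to a conjugation by $T_{\ad}(k)$, as in \eqref{rescale}.

Genericity refers to the Whittaker coefficients of \S\ref{RTF}; the character of $N(\A')$ used there is trivial on $(H\cap R_{k'/k}N)(\A)$. The {\it generic cuspidal spectrum} is the orthogonal complement, in the cuspidal spectrum, of the forms whose Whittaker function vanishes identically. The {\it $H$-period} of a cusp form on $G(\A')=H(\A')$ is its integral over $H(k)\backslash H(\A)$. We call $\Pi$ a {\it weak base change} of $\pi$ if their Hecke characters satisfy $c_\Pi=c_\pi\circ\bc$ at almost all places, split or not.

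The $G(k')$-orbits in $X_{k'}(k)$ are classified by the kernel of $H^1(k,H)\to H^1(k',H)$. This kernel is trivial, by the Hasse principle for the simply connected group $H$ and because the real places split. So for a cusp form $\phi$ we have
\begin{equation}\label{unfold}
(\theta_\Phi,\phi)_{L^2}=\int_{H(\A)\backslash G(\A')}\Phi(w_G\cdot g)\ \overline{\int_{H(k)\backslash H(\A)}\phi(yg)\,dy}\ dg.
\end{equation}

Let $\Phi$ and $f$ be as in \S\ref{RTF}, equal at the split places and matching at the inert ones. By Theorem \ref{Hecke}, $\varphi\cdot\Phi$ and $\bc(\varphi)\cdot f$ have the same property for every $\varphi$ in the Hecke algebra away from $S$. By Theorem \ref{theo transfer}(ii) and the relation $\prod_v\eta_v(\rho(z))=1$, their expansions \eqref{geom} agree term by term. Hence \eqref{separate} gives, for every $c$,
\begin{equation}\label{final}
I_c(\Phi)=\sum_{c'\circ\bc=c}J_{c'}(f).
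\end{equation}

\noindent\underline{Proof of Theorem \ref{global}(i)}: The orbit of $w_G$ is open in $X_{k'}(\A)$. By \eqref{unfold} there is thus a factorizable $\Phi$ such that $\theta_\Phi$ has a nonzero projection to $\Pi$. Applying a cuspidal idempotent above $v_0$, we may assume that $\Phi_{v_0}$ is a cusp form.

Take $S$ large and $c=c_\Pi$. As $\Pi$ lies in the generic cuspidal spectrum, the Whittaker function of $\theta_{\Phi,c}$ is not zero. A spherical Whittaker eigenfunction is determined by its value at $1$. So this function is nonzero at an element supported at $S$. Translating $\Phi$ by that element, we get $I_c(\Phi)\neq0$.

Theorem \ref{transfer} provides a matching $f$. By \eqref{final}, $J_{c'}(f)\neq0$ for some $c'$ with $c'\circ\bc=c$. Then $c'$ is the Hecke character of a generic cuspidal representation of $G(\A)$.

\vspace{2mm}

\noindent\underline{Proof of Theorem \ref{global}(ii)}: Let $\pi$ be the given representation. Choose $f$ such that $f^\flat$ is the convolution of a factorizable function $f_1$ with its adjoint. Then each $J_{c'}(f)$ is a sum of squared absolute values of Whittaker coefficients, so it is nonnegative. As $\pi$ is generic and supercuspidal at $v_0$, we can take $f_1$ to be a cusp form at $v_0$ and the unit function outside $S$, with $J_{c_\pi}(f)>0$.

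Let $\Phi$ be a matching function, given by Theorem \ref{transfer}, and let $c=c_\pi\circ\bc$. By \eqref{final}, $I_c(\Phi)>0$. So $\theta_{\Phi}$ has a nonzero projection to an irreducible summand $\Pi$ of the generic cuspidal spectrum with $c_\Pi=c$. By \eqref{unfold}, $\Pi$ has a nonzero $H$-period. $\blacksquare$

\end{document}
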